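\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb{C}}\nc{\PP}{\mathbb{P}}\nc{\ZZ}{\mathbb{Z}}
\nc{\CA}{\mathcal{A}}\nc{\CB}{\mathcal{B}}\nc{\D}{\mathcal{D}}\nc{\CH}{\mathcal{H}}
\nc{\CK}{\mathcal{K}}\nc{\CM}{\mathcal{M}}\nc{\CO}{\mathcal{O}}\nc{\CP}{\mathcal{P}}
\nc{\CS}{\mathcal{S}}\nc{\CW}{\mathcal{W}}\nc{\BD}{\mathbf{D}}
\nc{\sW}{\mathsf{W}}\nc{\sH}{\mathsf{H}}
\nc{\Hom}{\mathop{\mathsf{Hom}}\nolimits}
\nc{\Ext}{\mathop{\mathsf{Ext}}\nolimits}
\nc{\End}{\mathop{\mathsf{End}}\nolimits}
\nc{\Cone}{\mathop{\mathsf{Cone}}\nolimits}
\nc{\Ker}{\mathop{\mathsf{Ker}}\nolimits}
\nc{\HH}{\mathsf{HH}}\nc{\SL}{\mathsf{SL}}\nc{\id}{\mathsf{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
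\newtheorem{definition}[theorem]{Definition}

\title[A Jordan--H\"older theorem for K3 components]{A Jordan--H\"older theorem\\for K3 components of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semiorthogonal decompositions do not have the Jordan--H\"older property, so their components usually depend on choices.
We prove that the K3 category of a cubic fourfold does not.
On any smooth cubic fourfold, every admissible Calabi--Yau subcategory of positive dimension is a mutation of the Kuznetsov component,
and every decomposition with such a component refines to a mutation of the standard one.
The analogous statement holds for hypersurfaces of degree $d\ge 3$ in $\PP^{2d-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\BD(X)$ be the bounded derived category of a smooth projective complex variety.
A {\sf semiorthogonal decomposition} $\BD(X)=\langle\CA_1,\dots,\CA_m\rangle$ is a sequence of admissible subcategories
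which generate $\BD(X)$ and have no morphisms from right to left.
Mutations turn one decomposition into another with equivalent components.
The {\sf Jordan--H\"older property} asks that any two decompositions into indecomposable pieces have the same components, up to order and equivalence.

The property holds for $\PP^2$ by a theorem of Pirozhkov~\cite{Pi}, but fails in general.
The first geometric counterexample is due to B\"ohning, Graf von Bothmer and Sosna~\cite{BBS},
and Kuznetsov~\cite{K13} found one on a blowup of $\PP^3$.
Rational surfaces can contain phantoms~\cite{Kr}, and full exceptional collections need not be related by mutations~\cite{No}.

The property was wanted in order to treat individual components as invariants of a variety.
The main example is a smooth cubic fourfold, whose derived category consists of three line bundles and a K3 category.
Kuznetsov~\cite{K10} proposed this category as a test for rationality.
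Irrationality of the very general cubic has since been proved using quantum cohomology~\cite{KKPY}, which avoids the issue of uniqueness.
The counterexamples above leave open whether a cubic can contain a second K3 category, inequivalent to the first,
whose orthogonal might contain a phantom or have no exceptional objects.
We show that it cannot.

\begin{definition}
An admissible subcategory $\CK\subset\BD(X)$ is {\sf Calabi--Yau of dimension $c$} if it is nonzero and its Serre functor
is isomorphic to $[c]$ as a Fourier--Mukai functor.
\end{definition}

From now on $X\subset\PP=\PP(V)$ is a smooth hypersurface of degree $d\ge3$, where $\dim V=N=2d$.
We put $n=\dim X=2d-2$. There is a decomposition
\begin{equation}\label{std}
\BD(X)=\langle\CK_X,\CO_X,\CO_X(1),\dots,\CO_X(d-1)\rangle
\end{equation}
in which $\CK_X$ is indecomposable and Calabi--Yau of dimension $n-2$, see~\cite{K19}.

\begin{theorem}\label{main}
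Suppose that one component of a semiorthogonal decomposition of $\BD(X)$ is Calabi--Yau of dimension $n-2$.
Then all other components are generated by exceptional collections,
and the resulting refinement is obtained from~\eqref{std} by mutations.
\end{theorem}

A Calabi--Yau category of dimension $c$ has Hochschild homology in degrees $\pm c$,
while a cubic fourfold has it only in degrees $0,\pm2$. So for $d=3$ we obtain the following.

\begin{corollary}
Let $X$ be a smooth cubic fourfold. Every Calabi--Yau subcategory of positive dimension in $\BD(X)$
is a mutation of $\CK_X$, and in particular is equivalent to $\CK_X$.
Its orthogonal is generated by an exceptional triple and contains no phantoms.
\end{corollary}

\begin{corollary}
On a smooth cubic fourfold the Jordan--H\"older property holds for decompositions which have a K3 component.
\end{corollary}

This is less than the full Jordan--H\"older property of $\BD(X)$:
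we do not exclude decompositions into indecomposable pieces none of which is Calabi--Yau.
The closest earlier results we know are Pirozhkov's theorem and the theorem of Nordskova and Van den Bergh~\cite{NV}
that mutations are transitive on full exceptional collections of length four on Fano threefolds.
We borrow from both the idea of studying decompositions through spherical twists.

Kuznetsov~\cite{K19} constructs a Calabi--Yau component of $\BD(X)$ from any decomposition $\BD(\PP)=\langle\CB,\CB(d)\rangle$.
In Section~\ref{amb} we reverse his construction. We glue two copies of the orthogonal of a given Calabi--Yau component
and recognize the result as $\BD(\PP)$ by its group of autoequivalences.
In Sections~\ref{proj} and~\ref{lef} we find all possible $\CB$.

\section{The ambient space}\label{amb}

All categories carry DG enhancements, functors are given by bimodules, and $\Ext$'s of functors are those of bimodules.
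Let $j:X\to\PP$ be the embedding. We write $\omega$ for $\omega_X=\CO_X(-d)$ and for the functor of tensoring with it.
Since $\omega$ is also the conormal bundle, the functor $C=j^*j_*$ fits into a triangle
\begin{equation}\label{xi}
\omega[1]\to C\to\id\xrightarrow{\ \xi\ }\omega[2].
\end{equation}
The class $\xi$ is nonzero. Indeed, for $0\ne K\in\CK_X$ we have $j_*K\in\langle\CO(-d),\dots,\CO(-1)\rangle$,
so $CK\in\CK_X^\perp$ and $K$ is not a summand of $CK$.

The Hochschild--Kostant--Rosenberg isomorphism gives $\Hom(\id,\id)=\CC$, $\Ext^1(\id,\id)=0$, and
$\Ext^i(\id,\omega)=\bigoplus_{p+q=i}H^p(X,\Omega_X^{n-q})$.
The last space is zero for $i\le1$ and is $H^{n-1,1}(X)=\CC$ for $i=2$.
So $\xi$ spans $\Ext^2(\id,\omega)$, and~\eqref{xi} yields
\begin{equation}\label{van}
\Ext^i(C,\omega)=0\qquad\text{for $i\le2$.}
\end{equation}

Fix a decomposition $\BD(X)=\langle\CK,\CA\rangle$ with $\CK$ Calabi--Yau of dimension $n-2$.
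With $\CA'=\omega\CA$ we also have $\BD(X)=\langle\CA',\CK\rangle$.
Denote the embeddings of $\CK$, $\CA$, $\CA'$ by $k$, $a$, $a'$.

\begin{lemma}\label{cy}
We have $\Ext^i(a,\omega a)=\Ext^i(a',\omega a')=0$ for $i\le2$, and $C(\CK)\subset\CA'$.
\end{lemma}

\begin{proof}
By adjunction $\Ext^i(a,\omega a)=\Ext^{i-n}(\id_\CA,S_\CA)$, where $S$ denotes the Serre functor.
Additivity of Hochschild homology~\cite{K09} says that
\begin{equation*}
\Ext^i(\id,\omega)=\Ext^{i-n}(\id_\CK,S_\CK)\oplus\Ext^{i-n}(\id_\CA,S_\CA).
\end{equation*}
For $i=2$ the first summand is $\Hom(\id_\CK,\id_\CK)\ne0$. This proves the first claim for $\CA$, and hence for $\CA'\cong\CA$.

The adjoints of $k$ satisfy $S_\CK k^*\cong k^!S_X$, that is $k^*\cong k^!\omega[2]$. The composition
\begin{equation*}
\id\to kk^*\cong kk^!\omega[2]\to\omega[2]
\end{equation*}
evaluated on $K\in\CK$ has its cone in $\CK^\perp=\CA'$.
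In particular it is nonzero, so it is proportional to $\xi$, and $CK\in\CA'$.
\end{proof}

The class $\xi$ obstructs lifting objects to the first order neighbourhood of $X$, cf.~\cite{HT}. We use an abstract version of the category of such lifts.
Choose an enhancement in which $\omega$ is a DG functor and $\xi$ is a closed natural transformation.
Let $\CW$ be the DG category of pairs $(F,h_F)$, where $h_F:F\to\omega F$ has degree $1$ and $dh_F=\xi_F$.
A morphism is a pair $(\phi:F\to G,\ \chi:F\to\omega G)$ of maps of the same degree, with
\begin{gather*}
d(\phi,\chi)=\bigl(d\phi,\ d\chi+h_G\phi-(-1)^{|\phi|}\omega(\phi)h_F\bigr),\\
(\phi,\chi)(\phi',\chi')=\bigl(\phi\phi',\ \omega(\phi)\chi'+\chi\phi'\bigr).
\end{gather*}
This category is pretriangulated, and there is a triangle of $\CW$-bimodules
\begin{equation}\label{w}
\Hom^\bullet(F,\omega G)\to\Hom^\bullet_\CW(F,G)\to\Hom^\bullet(F,G).
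\end{equation}
The obstructions to lifting $a$ and $a'$ to this square zero extension are the restrictions of $\xi$.
They vanish by Lemma~\ref{cy}, and we fix such lifts. Let
\begin{equation*}
\CP=\langle\CA',\CA\rangle
\end{equation*}
be the gluing of $\CA'$ and $\CA$ along the bimodule $\Hom^\bullet_\CP(A',A)=\Hom^\bullet_\CW(A',A)$.
The bimodule has finite dimensional cohomology, so by~\cite{Or} the category $\CP$ is smooth and proper,
and is admissible in the derived category of a smooth projective variety.
The lifts define a functor $\tilde r:\CP\to\CW$.
Let $r:\CP\to\BD(X)$ be its composition with the forgetful functor, and let $e$ be the right adjoint of $r$.

\begin{lemma}\label{re}
There is an isomorphism $re\cong C$ compatible with the counits.
Moreover, if $rZ=0$ then $\Hom^\bullet(eF,Z)=0$ for all $F\in\BD(X)$.
\end{lemma}

\begin{proof}
We first compute $e$. For $K\in\CK$ we have $\Hom^\bullet(\CA,K)=0$, and hence $\Hom^\bullet(\CA',\omega K)=0$.
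Thus $\Hom^\bullet(A',CK)=\Hom^\bullet(A',K)$ for $A'\in\CA'$, and
\begin{equation*}
eK=CK\in\CA'\subset\CP.
\end{equation*}
For $A\in\CA$ consider the closed morphism $f_A=(0,\id):\omega A\to A$ of $\CP$.
Then $r(\Cone f_A)=A\oplus\omega A[1]$. Testing on $\CA$, and on $\CA'$ by~\eqref{w}, we see that the projection to $A$ identifies
\begin{equation*}
eA=\Cone(f_A:\omega A\to A).
\end{equation*}

Since $r$ factors through $\CW$, the composition $re\to\id\to\omega[2]$ comes with a null-homotopy.
This lifts the counit to a morphism $\nu:re\to C$.
For $K\in\CK$ the map $\nu_K$ is an endomorphism of $CK$ over $K$, hence the identity.
For $A\in\CA$ the homotopy $h$ on $\Cone f_A$ restricts to $\pm\id$ between the two copies of $\omega A[1]$,
so $\nu_A$ is triangular with invertible diagonal entries. Hence $\nu$ is an isomorphism.

If $rZ=0$, then $Z=\Cone(G'\to G)$ for some $G'\in\CA'$, $G\in\CA$ and a morphism which becomes invertible in $\BD(X)$.
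So $G\in\CA\cap\CA'$ inside $\BD(X)$, and~\eqref{w} gives
\begin{equation*}
\Hom^\bullet_\CP(A,Z)=\Hom^\bullet(A,G),\qquad\Hom^\bullet_\CP(A',Z)=\Hom^\bullet(A',\omega G).
\end{equation*}
Both $G$ and $\omega G$ lie in $\CK^\perp$, so $\Hom^\bullet_\CP(eK,Z)=\Hom^\bullet(CK,\omega G)=0$ by~\eqref{xi}.
Composition with $f_A$ is the isomorphism $\Hom^\bullet(A,G)\to\Hom^\bullet(\omega A,\omega G)$, so $\Hom^\bullet_\CP(eA,Z)=0$ too.
\end{proof}

By adjunction we now have
\begin{equation}\label{pts}
\Ext^\bullet(e\CO_x,e\CO_y)\cong\Ext^\bullet(C\CO_x,\CO_y)\cong\Ext^\bullet_\PP(\CO_x,\CO_y),\qquad x,y\in X,
\end{equation}
and the same holds in families. So the relative $\Ext^1$ sheaf of the family $e\CO_x$ is $T_\PP|_X$.
As $H^{>0}(X,\CO_X)=0$, we get $\Ext^{<0}(e,e)=0$, $\Hom(e,e)=\CC$ and $\Ext^1(e,e)=H^0(X,T_\PP|_X)$.

\begin{lemma}\label{hh}
The natural map $\HH^i(\CP)\to\Ext^i(e,e)$ is an isomorphism for $i\le1$.
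\end{lemma}

\begin{proof}
Under the identification $\Ext^i(e,e)=\Ext^i(r,r)$ this map is obtained by applying $\HH^i(\CP,-)$ to the morphisms of bimodules
\begin{equation*}
\Hom^\bullet_\CP(-,-)\to\Hom^\bullet_\CW(\tilde r-,\tilde r-)\to\Hom^\bullet(r-,r-).
\end{equation*}
The cone of the first morphism vanishes on pairs $(A',A)$, and $\CP$ has no morphisms from $\CA$ to $\CA'$.
So the Hochschild cohomology of this cone is the sum of that of its restrictions to $\CA$ and $\CA'$,
which is $\Ext^\bullet(a,\omega a)\oplus\Ext^\bullet(a',\omega a')$.
The fibre of the second morphism has Hochschild cohomology $\Ext^\bullet(r,\omega r)=\Ext^\bullet(re,\omega)=\Ext^\bullet(C,\omega)$.
Both vanish in degrees $\le2$, by Lemma~\ref{cy} and~\eqref{van}.
\end{proof}

\begin{proposition}\label{lift}
There is a decomposition $\BD(\PP)=\langle\CB(-d),\CB\rangle$ such that $j^*$ induces an equivalence $\CB\to\CA$.
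\end{proposition}

\begin{proof}
By To\"en and Vaqui\'e~\cite[Section 3]{TV}, the objects $Z\in\CP$ with $\Ext^{<0}(Z,Z)=0$ and $\End(Z)=\CC$
form a $\mathbb{G}_m$-gerbe over an algebraic space $\CM$, locally of finite type, with tangent spaces $\Ext^1(Z,Z)$.
Since $\HH^{<0}(\CP)=0$ and $\HH^0(\CP)=\CC$, the autoequivalences of $\CP$ form a group scheme with Lie algebra $\HH^1(\CP)$, again by~\cite{TV}.
Its identity component $\Gamma$ is an algebraic group acting on $\CM$.

By~\eqref{pts} the morphism $X\to\CM$, $x\mapsto e\CO_x$, is injective on points and on tangent vectors.
By Lemma~\ref{hh} the differential of the orbit map of $e\CO_x$ is the evaluation $H^0(X,T_\PP|_X)\to T_x\PP$, which is surjective.
So this orbit is open in $\CM$. As $X$ is connected, it lies in a single orbit $O$.
Thus $X$ is a closed subvariety of a homogeneous variety $O$ with $T_O|_X\cong T_\PP|_X$.
It is a divisor, with conormal bundle $\omega$.

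We claim that $O\cong\PP$. The Euler sequence gives
\begin{equation}\label{euler}
H^0(X,T_\PP|_X\otimes\omega^m)=H^1(X,T_\PP|_X\otimes\omega^m)=0\qquad\text{for $m\ge1$.}
\end{equation}
By the vanishing of $H^1$, the map $j$ extends to a morphism $\widehat O\to\widehat\PP$ of formal neighbourhoods of $X$.
On conormal bundles it acts by a scalar. If the scalar were zero, the first order neighbourhood of $X$ in $O$ would retract to $X$,
and $\omega^{-1}$ would be a summand of $T_O|_X$, contrary to~\eqref{euler}. So $\widehat O\cong\widehat\PP$.
By~\eqref{euler} a vector field on $\widehat\PP$ is determined by its image in $H^0(X,T_\PP|_X)=H^0(\PP,T_\PP)$,
so these vector fields form the Lie algebra $\mathfrak{sl}(V)$.
By Lemma~\ref{hh} the Lie algebra of $\Gamma$ maps to it isomorphically.
Hence $\SL(V)$ acts transitively on $O$, and a point $x\in X$ has the same stabilizer subalgebra in $O$ as in $\PP$.
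Parabolic subgroups are their own normalizers, so there is an equivariant isomorphism $O\cong\PP$ which is the identity on $X$.

The Brauer group of $\PP$ is trivial and every line bundle on $X$ extends to $\PP$.
So a suitable universal family on $O$ defines a functor $\Phi:\BD(\PP)\to\CP$ with $\Phi j_*\cong e$.
Any two points of $\PP$ can be moved into $X$ by $\SL(V)$.
So~\eqref{pts} and the Bondal--Orlov criterion~\cite{BO1} show that $\Phi$ is fully faithful.

Let $Z$ be left orthogonal to the image of $\Phi$. For $g\in\Gamma$ the object $gZ$ is left orthogonal to all $e\CO_x$, so $r(gZ)=0$.
By Lemma~\ref{re} it is also right orthogonal to all $e\CO_x$.
Thus $Z$ is right orthogonal to $\Phi\CO_p$ for all $p\in\PP$, and so to the image of $\Phi$.
This means that the image is a completely orthogonal summand of $\CP$. Since $\HH^0(\CP)=\CC$, the functor $\Phi$ is an equivalence.

Identify $\CP$ with $\BD(\PP)$, so that $e=j_*$ and $r=j^*$, and let $\CB$ be the component $\CA\subset\CP$.
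For $A\in\CB$ the fibre of the unit $A\to j_*j^*A$ is $A(-d)$. By the formula for $eA$ it is also $\omega A\in\CA'$.
So the other component of $\CP$ is $\CB(-d)$.
\end{proof}

\section{Spherical twists}\label{proj}

Let $R=\Lambda^\bullet V$, and let $P_i$, $i\in\ZZ$, be the free graded $R$-modules of rank one, with $\Hom(P_i,P_j)=\Lambda^{j-i}V$.
Let $\D$ be the homotopy category of bounded complexes of finite sums of the $P_i$.
The grading shift $\sigma:P_i\mapsto P_{i+1}$ acts on $\D$, and $\sigma^N$ is a Serre functor.
For each $m$ we have $\D=\langle\D_{<m},\D_{\ge m}\rangle$, with the components generated by the corresponding $P_i$.
Beilinson's collection $\Omega^{N-1}(N-1),\dots,\Omega^1(1),\CO$ identifies $\BD(\PP)$ with
\begin{equation*}
\CS=\langle P_0,\dots,P_{N-1}\rangle\subset\D.
\end{equation*}
Put $\sH(M,M')=\bigoplus_k\Hom^\bullet(M,\sigma^{kN}M')$, and call $k$ the {\sf internal degree}.
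Then $\sH(P_i,P_j)$ is one of $\Lambda^1V,\dots,\Lambda^{N-1}V$ if $i\not\equiv j\bmod N$,
and $\sH(P_j,P_j)=\CC\oplus\CC t$, where $t$ spans $\Lambda^NV$.
So for $j\in\ZZ/N$ there is a spherical twist (cf.~\cite{ST})
\begin{align*}
T_jM&=\Cone\bigl(\sH(P_j,M)\otimes P_j\to M\bigr),\\
T_j^{-1}M&=\Cone\bigl(M\to\sH(M,P_j)^*\otimes P_j\bigr)[-1].
\end{align*}
Here the internal grading of the vector space tells which of the $P_{j+kN}$ is meant.
A {\sf word} is a composition of the functors $T_j^{\pm1}$ and $\sigma^{\pm1}$.

Write $V=\CC x\oplus\CC y\oplus V'$. {\sf Weights} are taken with respect to the one-parameter subgroup of $\SL(V)$ acting on these summands with weights $1,-1,0$.
For $0<m<N$ the top weight of $\Lambda^mV$ is $1$, with weight space $x\wedge\Lambda^{m-1}V'$.
A complex is {\sf minimal} if the entries of its differential lie in $\Lambda^{>0}V$.

\begin{lemma}\label{descent}
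Let $M\in\D$ be an $\SL(V)$-equivariant complex such that the cohomology of $\sH(M,M)$ has weights at most $1$.
Then for some word $w$ the group $\SL(V)$ acts trivially on the multiplicity spaces of the minimal model of $wM$.
\end{lemma}

\begin{proof}
The hypothesis is preserved by words. Let $M=\bigoplus_{i\in\ZZ/N}U_i\otimes P_i$ be minimal and let $s$ be the top weight of $U=\bigoplus U_i$.
If $s=0$ we are done, so let $s\ge1$. Then the parts of $\sH(M,M)$ of weights $2s+1$ and $2s$ are acyclic.
We identify opposite weight spaces by the element $x\mapsto y$, $y\mapsto-x$ of $\SL(V)$, which fixes $V'$ and commutes with differentials.

Let $U^s$ be the top weight space, and let $\delta$ be the component of the differential from $U^s$ to $U^s$, taken modulo $x$ and $y$.
It has entries in $\Lambda^{>0}V'$, and $\delta^2=0$.
The weight $2s+1$ part of $\sH(M,M)$ consists of matrices from $U^{-s}\cong U^s$ to $U^s$ with entries in $x\wedge\Lambda^\bullet V'$, and its differential is $[\delta,-]$.
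Suppose $\delta\ne0$ and let $m$ be the least degree of its nonzero entries.
Applying to $\delta$ a suitable derivation $x\partial_z$, $z\in V'^*$, we get a cocycle with a nonzero entry in $x\wedge\Lambda^{m-1}V'$.
But coboundaries have entries in $x\wedge\Lambda^{\ge m}V'$. Hence $\delta=0$, and the weight $2s+1$ part must be zero.
It follows that $U^s$ lies in a single $U_j$. Put $W=U^s$.

The complex $\sH(P_j,M)$ now has weights at most $s$. Its weight $s$ part has a filtration with quotient $W$, middle factor $Y$ and subcomplex $Wt$,
where $Y$ is the weight $s$ part of $\bigoplus_{i\ne j}U_i\otimes\sH(P_j,P_i)$.
Let $\bar Y$ be the cohomology of $Y$, and let
\begin{equation*}
W\xrightarrow{\ \alpha\ }\bar Y\xrightarrow{\ \beta\ }W
\end{equation*}
be the maps induced by the differential.
The weight $2s$ part of $\sH(M,M)$ involves only maps from $U_j$ or to $U_j$, and $\sH(P_i,P_j)$ is dual to $\sH(P_j,P_i)$.
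So this part has a similar filtration, whose spectral sequence has first page
\begin{equation*}
\End(W)\to\Hom(W,\bar Y)\oplus\Hom(\bar Y,W)\to\End(W)\,t
\end{equation*}
with maps $\phi\mapsto(\alpha\phi,\pm\phi\beta)$ and $(u,v)\mapsto\beta u\pm v\alpha$.
By acyclicity it is exact in the middle.
Also $\bar Y\ne0$, because the outer terms differ by a shift of internal degree and cannot cancel each other.

Apply exactness to $(u,0)$, where $u:W\to\Ker\beta$ is arbitrary. We get $u=\alpha\phi$ with $\phi\beta=0$, so $u\beta=0$.
Hence either $\beta$ is injective, or $\beta=0$ and $\alpha$ is surjective.

The twists $T_j^{\pm1}$ do not change $U_i$ for $i\ne j$.
Up to shifts they replace $U_j$ by the cohomology of the cones of $\sH(P_j,M)\to U_j$ and of $U_jt\to\sH(P_j,M)$ respectively.
So no weights above $s$ appear, and $W$ is replaced by the cohomology of $\Cone\beta$ and of $\Cone\alpha$ respectively.
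One of these has dimension $\dim W-\dim\bar Y$. We conclude by induction on $(s,\dim W)$.
\end{proof}

\begin{lemma}\label{word}
For any decomposition $\CS=\langle\CS_1,\CS_2\rangle$ there is a word $w$ with
$w\D_{<0}=\langle\D_{<0},\CS_1\rangle$ and $w\D_{\ge0}=\langle\CS_2,\D_{\ge N}\rangle$.
\end{lemma}

\begin{proof}
Words commute with $\sigma^N$, so it is enough to map $\CS$ onto $\CS'=\langle\CS_2,\sigma^N\CS_1\rangle$.
Note that $\Hom^\bullet(\CS',\sigma^{kN}\CS')=0$ for $k<0$, and by Serre duality also for $k>1$.

The category $\CS'$ is the gluing of $\CS_2$ and $\CS_1$ along the bimodule $\Hom^\bullet(B,\sigma^NA)=\Hom^\bullet(A,B)^*$, where $A\in\CS_1$, $B\in\CS_2$.
Right mutation of $\CS_1$ through $\CS_2$ presents $\CS$ as the gluing of the same categories along $\Hom^\bullet(A,S_{\CS_2}B)^*[-1]$.
The two bimodules differ by an autoequivalence of $\CS_2$, so $\CS'\cong\CS$.
Let $M_0,\dots,M_{N-1}\in\CS'$ be minimal complexes corresponding to $P_0,\dots,P_{N-1}$.

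Each $M_i$ is equivariant. Indeed, since $\Ext^1(M_i,M_i)=0$, its isomorphism class is an open orbit in the variety of differentials,
and is therefore preserved by the connected group $\SL(V)$.
The algebraic group of pairs $(g,\ g^*M_i\cong M_i)$ thus surjects onto $\SL(V)$, and the surjection splits because $\SL(V)$ is semisimple and simply connected.

So $\SL(V)$ acts on the algebra $\bigoplus\Hom(M_i,M_l)=\bigoplus\Lambda^{l-i}V$. It preserves the quadratic relations and has no characters.
Hence it acts on all $\Hom(M_i,M_{i+1})$ by the same $N$-dimensional representation, which is $V$, $V^*$ or trivial,
and on the remaining spaces by its exterior powers.
By Serre duality Lemma~\ref{descent} applies to $\bigoplus M_i$.

After applying a word, we may therefore assume that all differentials have invariant entries, that is, multiples of $t$.
Being indecomposable, $M_i$ is then a string $P_m\xrightarrow{t}P_{m+N}\xrightarrow{t}\cdots\xrightarrow{t}P_{m+kN}$.
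The identity of $P_m$ gives a nonzero morphism $M_i\to\sigma^{-kN}M_i[k]$, so $k=0$ and $M_i$ is a shift of some $P_{m_i}$.
For $i<l$ we have $\dim\Hom(M_i,M_l)>1$, so $0<m_l-m_i<N$. Thus the $m_i$ are consecutive, and a power of $\sigma$ finishes the proof.
\end{proof}

To find out which words occur, we compare $R$ with a simpler algebra.
Let $\bar R$ be obtained from $R$ by setting to zero the products $\Lambda^pV\otimes\Lambda^qV\to\Lambda^{p+q}V$ with $p,q>0$ and $p+q<N$.
The categories $\bar\D$, $\bar\CS$ and the action of words are defined as before.
This is a variant of the zigzag algebra used by Licata~\cite{Li} to study free groups.
The proof of the next lemma adapts the Temperley--Lieb calculus for Soergel bimodules, cf.~\cite{EL}.

\begin{lemma}\label{transfer}
For any word $w$ and any $m,i\in\ZZ$, the complex $\Hom^\bullet(P_m,wP_i)$ is acyclic over $R$ if and only if it is acyclic over $\bar R$.
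\end{lemma}

\begin{proof}
We may assume that $w$ involves only twists.
Consider the functors $F_j=-\otimes P_j$ and $G_j=\sH(P_j,-)$ between graded vector spaces and free modules.
Up to internal shift they are adjoint on both sides, and $T_j=[F_jG_j\to\id]$, $T_j^{-1}=[\id\to F_jG_j]$.
So the terms of the complex $\sH(P_m,wP_i)=G_mwF_i(\CC)$ are sums of internal shifts of {\sf chains}
\begin{equation*}
G_{j_0}F_{j_1}G_{j_1}\cdots G_{j_{l-1}}F_{j_l}(\CC)=\sH(P_{j_0},P_{j_1})\otimes\dots\otimes\sH(P_{j_{l-1}},P_{j_l}).
\end{equation*}
Call $l\ge0$ the length of the chain, and call the chain {\sf reduced} if its neighbouring indices are distinct.
A chain of length $l$ has weights at most $l$. A reduced one has top weight exactly $l$ and sits in a single internal degree.

Call the units of the two adjunctions {\sf cups}, the counits {\sf caps}, and the action of $t$ on $F_j$ or $G_j$ a {\sf dot}.
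Let $\CH$ be the idempotent complete additive category generated by the shifted chains,
where a morphism is a linear combination of compositions of cups, caps and dots of internal degree zero,
considered as a pair of linear maps, one over $R$ and one over $\bar R$.
It is a Krull--Schmidt category with two functors to graded vector spaces, and our two complexes are the images of one complex over $\CH$.
The splitting $G_jF_j=\CC\oplus\CC t$ is given by cups, caps and dots, so every chain is a sum of shifted reduced chains of no greater length.

Dots slide along cups and caps. A cup followed by a cap either commutes with it, or cancels by a triangle identity, or forms a closed loop.
A loop $\id\to G_jF_j\to\id$, possibly with dots, is a scalar.
A loop $\id\to F_jG_j\to\id$ acts on the adjacent functor $F$ as a multiple of a dot.
These coefficients depend only on the products with values in $\Lambda^NV$, so they are the same for $R$ and $\bar R$.
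Hence each morphism is a combination of compositions in which all caps precede all cups.
Caps shorten a chain, cups lengthen it, and dots kill reduced chains. Therefore
\begin{itemize}
\item[$(*)$] a morphism between reduced chains of the same length $l$ is $c\cdot\id$ plus a morphism factoring through shorter chains, with $c=0$ if the two chains differ.
\end{itemize}
The second summand vanishes in weight $l$.

For an indecomposable $B\in\CH$ choose a reduced chain of least length $l(B)$ having $B$ as a summand.
By minimality the corresponding idempotent has $c\ne0$ in $(*)$, so over both algebras $B$ contains the whole weight $l(B)$ part of the chain.
Suppose $l(B)=l(B')=l$ and $f:B\to B'$ is nonzero in weight $l$ over one of the algebras.
By $(*)$ the chosen chains coincide, and the composition of $f$ with the inclusion of $B'$ and the projection to $B$ is a nonzero scalar in weight $l$.
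This endomorphism of $B$ is not nilpotent, so it is invertible and $f$ is an isomorphism.

Now remove contractible summands from our complex over $\CH$, so that no component of its differential between indecomposables is invertible.
If nothing remains in a given internal degree, both complexes are acyclic in that degree.
Otherwise let $l$ be the largest $l(B)$ occurring there. Over both algebras the weight $l$ part is nonzero and has zero differential, so neither complex is acyclic.
\end{proof}

An object $M$ lies in $\D_{<m}$ if and only if $\Hom^\bullet(P_l,M)=0$ for $l\ge m$,
and in $\D_{\ge m}$ if and only if this holds for $l<m-N$.
So the conditions $wP_i\in w'\D_{<m}$ and $wP_i\in w'\D_{\ge m}$ also do not depend on the algebra.

The algebra $\bar R$ has a second grading, with $\Lambda^0V$, $\Lambda^mV$ ($0<m<N$), $\Lambda^NV$ in degrees $0$, $1$, $2$.
From now on complexes in $\bar\D$ carry this grading too, $\Hom$'s are summed over its shifts, and subcategories are closed under them.
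This does not affect Lemma~\ref{transfer}.
The endomorphism algebra of $P_0\oplus\dots\oplus P_{N-1}$ over $\bar R$ has radical square zero.
It is Koszul dual to the path algebra of the acyclic quiver $Q$ with vertices $0,\dots,N-1$ and $\binom{N}{l-i}$ arrows between $i<l$.
Koszul duality~\cite{BGS}, followed by forgetting the grading, gives an exact functor
\begin{equation*}
\kappa:\bar\CS\to\BD(Q)
\end{equation*}
which takes the $P_i$ to the simple modules and is bijective on the sums of $\Hom$'s over all shifts.

We use two facts about $\BD(Q)$. Every admissible subcategory is generated by an exceptional collection~\cite[Theorem A.4]{HK}.
Exceptional collections of length $N$ are full, and up to shifts they form one orbit under mutations~\cite{CB}.

\begin{proposition}\label{adm}
Every admissible subcategory of $\CS=\BD(\PP)$ is generated by an exceptional collection of objects of the form $wP_0$.
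\end{proposition}

\begin{proof}
Let $\CS=\langle\CS_1,\CS_2\rangle$ and take $w$ from Lemma~\ref{word}.
By Lemma~\ref{transfer} we have $\bar\D_{\ge N}\subset w\bar\D_{\ge0}\subset\bar\D_{\ge0}$.
Hence $\bar\CS_1=\bar\CS\cap w\bar\D_{<0}$ and $\bar\CS_2=\bar\CS\cap w\bar\D_{\ge0}$ form a semiorthogonal decomposition of $\bar\CS$,
and their images under $\kappa$ generate one of $\BD(Q)$.
So some sequence of mutations turns $(P_0,\dots,P_{N-1})$ into a collection in $\bar\CS$ whose first $k$ terms lie in $\bar\CS_1$ and whose other terms lie in $\bar\CS_2$.

Mutations are given by words, in the same way over both algebras.
Indeed, if $v$ is a word and $(vP_0,F)$ is an exceptional pair in $\CS$ or $\bar\CS$, then $\sH(vP_0,F)$ has cohomology only in internal degree zero, by Serre duality.
So the left mutation of $F$ is $vT_0v^{-1}F$. Similarly, right mutation through $vP_0$ is $vT_0^{-1}v^{-1}$.
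Thus the mutated collection is $(w_1P_0,\dots,w_NP_0)$ for some words $w_i$, and the same words give a full exceptional collection of $\CS$.
By Lemma~\ref{transfer} its first $k$ terms lie in $\CS_1$ and the others in $\CS_2$.
\end{proof}

\section{Lefschetz collections}\label{lef}

Call $(F_1,\dots,F_d)$ a {\sf Lefschetz collection} if $(F_1,\dots,F_d,F_1(d),\dots,F_d(d))$ is a full exceptional collection on $\PP$.
Such collections are preserved by mutations and, by Serre duality, by the {\sf rotation}
\begin{equation*}
(F_1,\dots,F_d)\mapsto(F_d(-d),F_1,\dots,F_{d-1})
\end{equation*}
and its inverse.

Any two vertices of $Q$ are joined by at least two arrows. So its Weyl group $\sW$ is the free product of the groups of order two
generated by the simple reflections $s_i$, $i\in\ZZ/N$.
Let $\widehat\sW=\sW\rtimes\langle\tau\rangle$, where $\tau^2=1$ and $\tau s_i\tau=s_{i+d}$.
It is the free product of the groups of order two generated by $s_0,\dots,s_{d-1},\tau$, and has the Coxeter element
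\begin{equation*}
\gamma=s_0s_1\cdots s_{d-1}\tau,\qquad\gamma^2=s_0s_1\cdots s_{N-1}.
\end{equation*}

\begin{lemma}\label{refl}
One can assign to each exceptional object $F$ on $\PP$ a reflection $s(F)\in\sW$, which determines $F$ up to shift, so that
\begin{enumerate}
\item mutation through $F$ corresponds to conjugation by $s(F)$;
\item the product of the reflections of a full exceptional collection is $\gamma^2$;
\item $s(F(-d))=\gamma s(F)\gamma^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{adm} we have $F=wP_0$ up to shift. Put $\bar F=wP_0\in\bar\CS$.
The objects $wP_0$ and $w'P_0$ agree up to shift exactly when $w^{-1}w'P_0\in\D_{\ge0}\cap\D_{<1}$.
So by Lemma~\ref{transfer} the map $F\mapsto\bar F$ is well defined and injective up to shifts, and it preserves semiorthogonality.
We saw above that it commutes with mutations.
Let $s(F)$ be the reflection in the class of $\kappa\bar F$.
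This class is a real root, and an exceptional representation of $Q$ is determined by its class.
Then (1) is clear, and (2) follows from transitivity of mutations in $\BD(Q)$.

Consider the word $L=T_0\sigma$. For $0\le i<N-1$ it takes $P_i$ to the left mutation of $P_{i+1}$ through $P_0$, and it takes $P_{N-1}$ to a shift of $P_0$.
So it preserves $\CS$ and $\bar\CS$. On $\BD(\PP)$ it takes $\CO$ to a shift of $\CO(-1)$.
By~\cite{BO2} it is then the twist by $\CO(-1)$, up to a shift and an automorphism of $\PP$, and automorphisms fix exceptional objects.
On the other hand, $L$ induces an isometry of $K_0(Q)$ which conjugates $s_i$ to $s_0s_{i+1}s_0$.
The $d$-th power of this automorphism of $\sW$ is conjugation by $\gamma$, which proves (3).
\end{proof}

\begin{proposition}\label{trans}
Up to shifts, any two Lefschetz collections are related by mutations and rotations.
\end{proposition}

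\begin{proof}
Given a Lefschetz collection, put $t_i=s(F_i)$ and $\pi=t_1\cdots t_d$.
By Lemma~\ref{refl} we have $\pi\cdot\gamma^{-1}\pi\gamma=\gamma^2$, so $u=\pi^{-1}\gamma$ is an involution.
In a free product of groups of order two every involution is conjugate to a generator. Thus
\begin{equation*}
\gamma=t_1\cdots t_d\,u
\end{equation*}
is a factorization of the Coxeter element of $\widehat\sW$ into $d+1$ reflections, and it determines the collection up to shifts.
By a theorem of Igusa and Schiffler~\cite[Theorem 1.4]{IS}, the braid group on $d+1$ strands acts transitively on such factorizations.

Only the last factor lies outside $\sW$. So a braid relating the factorizations of two Lefschetz collections returns the last strand to its place.
Such braids form the subgroup generated by $b_1,\dots,b_{d-1},b_d^2$, where the $b_i$ are the standard generators~\cite{Ch}.
The braids $b_1,\dots,b_{d-1}$ act by mutations of the collection.
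One of $b_d^{\pm2}$ conjugates $t_d$ and $u$ by $t_du=t_{d-1}\cdots t_1\gamma$.
By Lemma~\ref{refl} this is the effect of the rotation, followed by the right mutation of $F_d(-d)$ through $F_1,\dots,F_{d-1}$.
All these operations are invertible, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Mutate the Calabi--Yau component to the first position. This leaves the other components unchanged,
so we may assume that the decomposition is $\langle\CK,\CA_2,\dots,\CA_m\rangle$.
By Proposition~\ref{lift} the categories $\CA_i$ are restrictions of admissible subcategories $\CB_i\subset\BD(\PP)$,
and $\CB=\langle\CB_2,\dots,\CB_m\rangle$ satisfies $\BD(\PP)=\langle\CB,\CB(d)\rangle$.
By Proposition~\ref{adm} each $\CB_i$ has a full exceptional collection, and together these form a Lefschetz collection.

For any Lefschetz collection the functor $j^*$ is fully faithful on its span, because $\Hom^\bullet(F_i,F_l(-d))=0$.
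So it gives a decomposition
\begin{equation*}
\BD(X)=\langle\CK_F,j^*F_1,\dots,j^*F_d\rangle.
\end{equation*}
A mutation of the collection is a mutation of this decomposition.
The rotation amounts to mutating $j^*F_d$ to the far left, where it becomes $j^*F_d(-d)$ up to shift, and then mutating $\CK_F$ through it.
The collection $(\CO,\dots,\CO(d-1))$ gives~\eqref{std}, so Proposition~\ref{trans} completes the proof.
\end{proof}

\begin{thebibliography}{KKPY}

\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg, W.~Soergel, {\em Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).

\bibitem[BBS]{BBS} C.~B\"ohning, H.-C.~Graf von Bothmer, P.~Sosna, {\em On the Jordan--H\"older property for geometric derived categories}, Adv. Math. 256 (2014).

\bibitem[BO1]{BO1} A.~Bondal, D.~Orlov, {\em Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.

\bibitem[BO2]{BO2} A.~Bondal, D.~Orlov, {\em Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. 125 (2001).

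\bibitem[Ch]{Ch} W.-L.~Chow, {\em On the algebraical braid group}, Ann. of Math. 49 (1948).

\bibitem[CB]{CB} W.~Crawley-Boevey, {\em Exceptional sequences of representations of quivers}, in: Representations of algebras (Ottawa, 1992), CMS Conf. Proc. 14 (1993).

\bibitem[EL]{EL} B.~Elias, N.~Libedinsky, {\em Indecomposable Soergel bimodules for universal Coxeter groups}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[HK]{HK} A.~Hubery, H.~Krause, {\em A categorification of non-crossing partitions}, J. Eur. Math. Soc. 18 (2016).

\bibitem[HT]{HT} D.~Huybrechts, R.~Thomas, {\em Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

\bibitem[IS]{IS} K.~Igusa, R.~Schiffler, {\em Exceptional sequences and clusters}, J. Algebra 323 (2010).

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, {\em Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

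\bibitem[Kr]{Kr} J.~Krah, {\em A phantom on a rational surface}, Invent. Math. 235 (2024).

\bibitem[K09]{K09} A.~Kuznetsov, {\em Hochschild homology and semiorthogonal decompositions}, arXiv:0904.4330.

\bibitem[K10]{K10} A.~Kuznetsov, {\em Derived categories of cubic fourfolds}, in: Cohomological and geometric approaches to rationality problems, Progr. Math. 282 (2010).

\bibitem[K13]{K13} A.~Kuznetsov, {\em A simple counterexample to the Jordan--H\"older property for derived categories}, arXiv:1304.0903.

\bibitem[K19]{K19} A.~Kuznetsov, {\em Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. 753 (2019).

\bibitem[Li]{Li} A.~Licata, {\em On the 2-linearity of the free group}, arXiv:1606.06444.

\bibitem[No]{No} A.~Nordskova, {\em Disconnected $\mathrm{Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[NV]{NV} A.~Nordskova, M.~Van den Bergh, {\em Full exceptional collections on Fano threefolds and the braid group action}, preprint (2024).

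\bibitem[Or]{Or} D.~Orlov, {\em Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016).

\bibitem[Pi]{Pi} D.~Pirozhkov, {\em Admissible subcategories of del Pezzo surfaces}, Adv. Math. 424 (2023).

\bibitem[ST]{ST} P.~Seidel, R.~Thomas, {\em Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem[TV]{TV} B.~To\"en, M.~Vaqui\'e, {\em Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\end{thebibliography}

\end{document}
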